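\documentclass{amsproc}
\usepackage{amssymb,amsmath,amsfonts}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[The Donald--Flanigan Problem for Linear Groups]{The Donald--Flanigan Problem for the Finite Linear Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every finite field $\Fq$ and all large $n$, the group algebras of $GL_n(\Fq)$, of $SL_n(\Fq)$ and of the simple group $PSL_n(\Fq)$ in the defining characteristic have no separable deformation. The reason is that tensor powers of the natural representation survive in every deformation, together with their self-extensions of degree two.
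\end{abstract}

\maketitle

\section*{Introduction}

A deformation of a $k$-algebra $A$ is an associative product on $A[[t]]$ which agrees with the given one modulo $t$. Gerstenhaber showed in \cite{g} that such products are governed by $H^2(A,A)$ and $H^3(A,A)$. In \cite{st} (see also \cite{ss}), Staic built a cohomology theory for the deformations that carry an additional structure, namely that of an algebra over a commutative ring $B$. Here we consider the converse question: which structures is \emph{every} deformation of $A$ forced to carry?

For group algebras this is an old problem. Let $G$ be a finite group and $k$ a field of characteristic $p$. By Maschke's theorem, $kG$ becomes separable when it is lifted to characteristic zero. Donald and Flanigan conjectured in 1974 that the same can be done without changing the characteristic, that is, $kG$ has a deformation which is separable over $k((t))$. This is true for abelian groups \cite{df}, for groups whose Sylow $p$-subgroup is cyclic \cite{sc} or is normal and abelian \cite{gs1} (with $k$ large enough), for the symmetric groups \cite{gs2}, and for all but six of the irreducible finite reflection groups \cite{ggs}. It is also true for the quaternion group, which was once thought to be a counterexample \cite{bg}. Further families are treated in \cite{gi} and \cite{ga}. For the symmetric groups the solution comes from the Hecke algebra. As far as we know, the problem has not been decided for the linear groups of large rank in their own characteristic.

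Our main result is that the conjecture fails for these groups. More precisely, \emph{for every power $q$ of $p$ there is an integer $n_0$ such that, if $n\geq n_0$ and $G$ is one of
$$GL_n(\Fq),\quad SL_n(\Fq),\quad PGL_n(\Fq),\quad PSL_n(\Fq),$$
then no deformation of $kG$ is separable} (Corollary \ref{cor}). In particular, the conjecture fails for infinitely many simple groups in each characteristic. We deduce this from a rigidity statement (Theorem \ref{main}). If $V$ is the natural representation, $a\geq 2$ is fixed and $n$ is large, then $V^{\otimes a}$ extends to a module over every deformation of $kG$, and $\Ext^2(V^{\otimes a},V^{\otimes a})$ keeps its dimension.

Any proof has to distinguish $k[[t]]$ from the ring of Witt vectors, over which these statements are false. We use the Witt vectors as a tool. We find a finite family $\cM$ of $kG$-modules with two properties. First, if all of them lift to a deformation of $kG$ over an Artinian ring $R$, then $p=0$ in $R$. Second, the obstructions to lifting them lie in a vector space of dimension one. A nonzero obstruction over $k[[t]]$ could therefore be cancelled against the obstruction over the Witt vectors. This would give a lift over a ring in which $p\neq 0$, contrary to the first property.

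The cohomological input comes from the work of Franjou, Lannes and Schwartz \cite{fls}, of Franjou, Friedlander, Scorichenko and Suslin \cite{ffss}, and of Betley \cite{be}. The use of a modular representation to force $p=0$ goes back to Serre \cite{se}, and the fact that $V$ does not lift to the Witt vectors of length two is classical \cite{sa}. In those settings the group still acts after lifting. In ours it does not, and most of the work goes into recovering a symmetric group from the deformed algebra.

In the last section we return to the setting of \cite{st}. For $q$ odd and $n$ large, we show that every deformation of $kGL_n(\Fq)$ is an algebra over $B=k[x]/(x^2)$, with $x$ acting nontrivially.

\section{Preliminaries}

\subsection{Lifts of Algebras and Modules}

Unless we say otherwise, $k$ is an algebraically closed field of characteristic $p$, and $q$ is a power of $p$. The letter $R$ denotes either $k[[t]]$ or a commutative Artinian local ring with residue field $k$, and $\m$ is its maximal ideal. We do \emph{not} assume that $p=0$ in $R$.

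A \emph{lift} of a finite dimensional $k$-algebra $A$ to $R$ is an $R$-algebra $\Lambda$, free of finite rank over $R$, with an identification $\Lambda/\m\Lambda=A$. A deformation is a lift to $k[[t]]$. Lifts of finite dimensional modules and bimodules are defined in the same way, so they are free over $R$. A lift of a submodule or of a subalgebra is required to be a direct summand over $R$. Lifts of graded objects are graded. In an induction on the length of $R$, we denote by $\tau$ a nonzero element of $\m$ such that $\m\tau=0$.

The next three lemmas are standard.

\begin{lemma}\label{flat}
Let $\wt M$ and $\wt N$ be lifts to $\Lambda$ of the $A$-modules $M$ and $N$. If $\Ext_A^{b-1}(M,N)=\Ext_A^{b+1}(M,N)=0$, then $\Ext^b_\Lambda(\wt M,\wt N)$ is free over $R$, and its reduction modulo $\m$ is $\Ext_A^b(M,N)$.
\end{lemma}
\begin{proof}
A resolution $P$ of $\wt M$ by finitely generated free $\Lambda$-modules reduces to a resolution of $M$. The complex $\Hom_\Lambda(P,\wt N)$ consists of finitely generated free $R$-modules. Hence it is the direct sum of a contractible complex and a complex whose differential vanishes modulo $\m$. The latter has rank $\dim\Ext_A^i(M,N)$ in degree $i$.
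\end{proof}

Reduction respects Yoneda products. Taking $b=0$ we see that if $\Ext^1_A(M,M)=0$, then any two lifts of $M$ to $\Lambda$ are isomorphic.

Suppose that $R$ is Artinian, $J\subset\m$ is an ideal with $\m J=0$, and $M'$ is a lift of $M$ to $\Lambda/J\Lambda$. Choose a resolution of $M'$ by finitely generated free modules, and lift the matrices of its differential to $\Lambda$. The resulting map $\partial$ satisfies $\partial^2\equiv 0$ modulo $J$, and it commutes with $\partial^2$. So $\partial^2$ defines a class
$$o(M')\in J\otimes_k\Ext_A^2(M,M).$$

\begin{lemma}\label{obs}
i) If $o(M')=0$, then $M'$ extends to a lift of $M$ to $\Lambda$.

ii) Let $N'$ be a lift of $N$ to $\Lambda/J\Lambda$. If $f\in\Ext^b_A(M,N)$ is the reduction of a class in $\Ext^b_{\Lambda/J\Lambda}(M',N')$, then $o(N')f=f\,o(M')$.
\end{lemma}
\begin{proof}
i) We have $\partial^2=[\partial,\eta]$ for some $\eta$ with entries in $J\Lambda$, so $(\partial-\eta)^2=0$. The new complex is exact modulo $\m$ in positive degrees, hence its homology in degree zero is free over $R$.

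ii) Represent the given class by a chain map, and lift it to a map $\wt f$ over $\Lambda$. Then $g=[\partial,\wt f]$ has entries in $J\Lambda$, and $\partial^2\wt f-\wt f\partial^2=[\partial,g]$.
\end{proof}

\begin{lemma}\label{sub}
Let $R$ be Artinian, $\wt N$ a lift of $N$, and $N_0\subset N$ a submodule. If $\Ext^1_A(N_0,N/N_0)=0$, then $N_0$ lifts to a submodule of $\wt N$. If $\Hom_A(N_0,N/N_0)=0$, then there is at most one such lift. In the graded case it is enough that these groups vanish in internal degree zero.
\end{lemma}
\begin{proof}
Extend a lift of $N_0$ modulo $\tau$ to a direct summand $\wt N_0$ of the $R$-module $\wt N$. For $a\in\Lambda$ and $x\in\wt N_0$, the image of $ax$ in $\wt N/\wt N_0$ is $\tau\phi(a)(x)$, where $\phi:A\to\Hom_k(N_0,N/N_0)$ is a derivation. The choices of $\wt N_0$ form a torsor under $\Hom_k(N_0,N/N_0)$, and a change of choice alters $\phi$ by the corresponding inner derivation. Both claims follow by induction on the length of $R$.
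\end{proof}

\subsection{Extensions Between Symmetric Powers}\label{functors}

Let $\cF$ be the category of functors from finite dimensional $\Fq$-vector spaces to $\Fq$-vector spaces. We extend scalars from $\Fq$ to $k$ without changing the notation. We write $I$ for the inclusion functor, $S^c$ for the $c$-th symmetric power, $T^c=I^{\otimes c}$, and $S^\lambda=S^{\lambda_1}\otimes\dots\otimes S^{\lambda_l}$ for $\lambda\in\mathbb{N}^l$. We need four known facts.

\medskip
(F1) (\cite{fls}) The Yoneda algebra of $I$ is
$$\cE=\Ext^*_\cF(I,I)=k[e_0,e_1,\dots]/(e_0^p,e_1^p,\dots),\qquad \deg e_i=2p^i.$$
The right $\cE$-module $\Ext^*_\cF(I,S^{q^r})$ is generated by the map $v\mapsto v^{q^r}$, whose annihilator is the ideal generated by the $e_i$ with $p^i<q^r$. For every other $S^\lambda$ one has $\Ext^*_\cF(I,S^\lambda)=0$.

\medskip
(F2) For $\alpha:\{1,\dots,c\}\to\{1,\dots,l\}$ and $r\in\mathbb{N}^c$ such that $\sum_{\alpha(j)=i}q^{r_j}=\lambda_i$ for all $i$, define
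$$\theta_{\alpha,r}:T^c\to S^\lambda,\qquad v_1\otimes\dots\otimes v_c\mapsto\bigotimes_{i=1}^l\ \prod_{\alpha(j)=i}v_j^{q^{r_j}}.$$
Let $e_{i,j}$ be the class $e_i$ placed in the $j$-th factor of $T^c$, and put $x_j=e_{0,j}$. The exponential property \cite[Section 1]{ffss} and (F1) give
$$\Ext^*_\cF(T^c,S^\lambda)=\bigoplus_{\alpha,r}\theta_{\alpha,r}\,\cE^{\otimes c},$$
where the annihilator of $\theta_{\alpha,r}$ is generated by the $e_{i,j}$ with $p^i<q^{r_j}$. In particular $\Ext^*_\cF(T^2,I)=0$, and
$$\Ext^*_\cF(T^c,T^c)=\cE^{\otimes c}\rtimes\Sigma_c,$$
where $\Sigma_c$ is the symmetric group. Also, $\Hom_\cF(T^c,S^c)$ is spanned by the product map $\pi$. Since $\pi$ is onto, $\End_\cF(S^c)=k$.

\medskip
(F3) (\cite[Theorem 6.3 and Section 1]{ffss}) The product $m$ and the coproduct $\Delta$ of the symmetric algebra define a convolution $f*g=m(f\otimes g)\Delta$ on $\bigoplus_{\lambda,\mu\in\mathbb{N}^l}\Ext^*_\cF(S^\lambda,S^\mu)$. For $l=1$ this is a divided power algebra on
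$$\bigoplus_{r\geq0}\Ext^*_\cF(I,S^{q^r})\ \oplus\ \bigoplus_{r\geq1}\Ext^*_\cF(S^{q^r},I).$$
Here $\Ext^b_\cF(S^{q^r},I)$ has dimension one if $b\geq0$ and $b\equiv-2$ modulo $2q^r$, and it is zero otherwise. For general $l$ one gets the tensor product of $l^2$ copies of this algebra, one for each choice of a factor in the source and a factor in the target.

We use only two consequences. The groups $\Ext^b_\cF(S^\lambda,S^\mu)$ vanish for odd $b$. Every class of degree two is a sum of convolutions of a class of degree zero with a copy of $e_0$ or, when $q=2$, with a copy of the generator $\kappa$ of $\Ext^2_\cF(S^2,I)$.

\medskip
(F4) Put $V=\Fq^n$. By a \emph{linear group of degree $n$} we mean a group $G=\Gamma/Z$, where $SL_n(\Fq)\subset\Gamma\subset GL_n(\Fq)$ and $Z\subset\Gamma$ is a group of scalar matrices. Fix $\lambda$, $\mu$ and $b$. For all large $n$, and all such $G$ for which $Z$ acts trivially on $S^\lambda(V)$ and $S^\mu(V)$, evaluation at $V$ is an isomorphism
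$$\Ext^b_\cF(S^\lambda,S^\mu)\to\Ext^b_{kG}(S^\lambda(V),S^\mu(V)).$$

For $G=GL_n(\Fq)$ this is the theorem of Betley \cite{be} and Suslin \cite[Appendix]{ffss}, combined with Dwyer's stability theorem \cite{dw}. The other cases follow from it. Indeed, stability with these coefficients holds for $SL_n(\Fq)$ as well (\cite{vdk}, see also \cite{rw}). So for large $n$ the restriction map from $\Ext^b$ over $SL_n(\Fq)$ to the analogous group for $SL_{n-1}(\Fq)$ and $\Fq^{n-1}$ is injective. The matrices $\mathrm{diag}(1,\dots,1,u)$ act trivially on its target, hence $GL_n(\Fq)$ acts trivially on its source. It remains to note that $\Gamma/SL_n(\Fq)$ and $Z$ have order prime to $p$.

\section{Deformations of a Wreath Product}

\subsection{Motivation}

The map $I\to S^p$, $v\mapsto v^p$, is killed by the coproduct $S^p\to T^p$, while the composite $S^p\to T^p\to S^p$ is multiplication by $p!$. So one expects that these modules can be lifted together only when $p=0$. This computation, however, uses the action of $\Sigma_p$ on $T^p$. After a deformation, $k\Sigma_p$ might be replaced by a Hecke algebra and $p$ by a quantum integer, and a quantum integer can vanish in characteristic zero.

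To exclude this we use the classes $e_{i,j}$. It is a familiar principle that a group element contributes to the deformations of a crossed product only if its fixed locus has codimension at most two (compare \cite{eg}). In this section we prove a statement of the same kind for truncated polynomial rings in characteristic $p$, to all orders.

\subsection{Lifting the Symmetric Group}\label{wreath}

Fix $Q=p^h\geq4$ and $d\geq2$, and write $\Sigma=\Sigma_d$. Consider the graded algebras
$$D=k[e_{i,j}\,:\,0\leq i<h,\ 1\leq j\leq d]/(e_{i,j}^p),\qquad C=D\rtimes\Sigma=\bigoplus_{w\in\Sigma}Dw,$$
where $\deg e_{i,j}=2p^i$ and $we_{i,j}=e_{i,w(j)}w$. Let
$$Y=\bigoplus_{j=1}^dy_jC$$
be the graded $C$-bimodule which is free as a right module on elements $y_j$ of degree $2Q$, where $y_j$ commutes with $D$ and $wy_j=y_{w(j)}w$.

\begin{lemma}\label{twisted}
If $w\neq1$, then the Hochschild cohomology groups $H^0(D,Dw)$ and $H^1(D,Dw)$ vanish in internal degree zero.
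\end{lemma}
\begin{proof}
Choose a homogeneous basis $z_1,z_2,\dots$ of the span of the $e_{i,j}$ such that the elements $\ell_i=z_i-w(z_i)$ are linearly independent for $i\leq r$ and zero for $i>r$. Then $D$ is free, hence injective, over the self-injective subalgebra $D_1=k[\ell_1,\dots,\ell_r]/(\ell_1^p,\dots,\ell_r^p)$. The common annihilator of the $\ell_i$ is $(\ell_1\cdots\ell_r)^{p-1}D$. Each of the degrees $2,2p,\dots,2p^{h-1}$ occurs among $\ell_1,\dots,\ell_r$, so this annihilator lies in degrees $\geq2(Q-1)$. This proves the claim for $H^0$.

Let $\phi:D\to Dw$ be a derivation of degree zero, and write $\phi(z_i)=g_iw$. The relations of $D$ give
$$\ell_ig_j=\ell_jg_i,\qquad \ell_i^{p-1}g_i=0.$$
Thus $\ell_i\mapsto g_i$, for $i\leq r$, defines a $D_1$-linear map from the maximal ideal of $D_1$ to $D$. By injectivity it is multiplication by an element of $D$, which we may take of degree zero. After subtracting an inner derivation we have $g_i=0$ for $i\leq r$. Then every $g_j$ is killed by all the $\ell_i$. Since $\deg g_j\leq 2Q/p<2(Q-1)$, we get $g_j=0$.
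\end{proof}

\begin{proposition}\label{propwreath}
Let $\wt C$ be a lift of $C$ to an Artinian ring $R$, and suppose that $Y$ lifts to a $\wt C$-bimodule $\wt Y$. Then $D$ lifts to a subalgebra $\wt D\subset\wt C$, and every $w\in\Sigma$ has a lift $\wt w\in\wt C^0$ that normalizes $\wt D$. Moreover, $\wt w_1\wt w_2\in R^\times\,\wt{w_1w_2}$ for all $w_1$, $w_2\in\Sigma$.
\end{proposition}
\begin{proof}
Write $C=D\oplus C_*$ and $Y=Y_1\oplus Y_*$, where $C_*=\bigoplus_{w\neq1}Dw$, $Y_1=\bigoplus_jy_jD$ and $Y_*=\bigoplus_jy_jC_*$.

We construct $\wt D$ by induction on the length of $R$. Suppose that $D$ has been lifted to a subalgebra $D'$ modulo $\tau$. By Lemmas \ref{sub} and \ref{twisted}, $Y_1$ lifts to a $D'$-subbimodule $Y_1'$ of $\wt Y/\tau\wt Y$. Extend $D'$ and $Y_1'$ to graded direct summands $\wt D\subset\wt C$ and $\wt Y_1\subset\wt Y$ over $R$. For $a,b\in\wt D$ and $y\in\wt Y_1$ we can write
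$$ab\equiv\tau\gamma(a,b)\ \bmod\wt D,\qquad ay\equiv\tau\lambda(a,y)\ \bmod\wt Y_1,\qquad ya\equiv\tau\rho(y,a)\ \bmod\wt Y_1.$$
Here $\gamma:D\otimes D\to C_*$, $\lambda:D\otimes Y_1\to Y_*$ and $\rho:Y_1\otimes D\to Y_*$ have degree zero. Associativity, taken modulo $\wt Y_1$, gives for $a,b\in D$ and $y\in Y_1$
\begin{eqnarray*}
\gamma(a,b)y+\lambda(ab,y)&=&a\lambda(b,y)+\lambda(a,by),\\
\lambda(a,y)b+\rho(ay,b)&=&a\rho(y,b)+\lambda(a,yb),\\
\rho(y,a)b+\rho(ya,b)&=&y\gamma(a,b)+\rho(y,ab).
\end{eqnarray*}
Put $\phi_j(a)=\lambda(a,y_j)-\rho(y_j,a)$. Because $y_j$ commutes with $D$, these identities imply
$$a\phi_j(b)-\phi_j(ab)+\phi_j(a)b=\gamma(a,b)y_j-y_j\gamma(a,b)=\sum_{w\neq1}(y_{w(j)}-y_j)\gamma_w(a,b),$$
where $\gamma_w$ is the component of $\gamma$ in $Dw$. Given $w\neq1$, choose $j$ with $w(j)\neq j$ and project this equation onto $y_jDw$. We find that $\gamma_w$ is a coboundary. Hence $\gamma$ is the coboundary of a map $\eta:D\to C_*$ of degree zero. If we replace $\wt D$ by $\{a-\tau\eta(a):a\in\wt D\}$, it becomes closed under multiplication. Its part of degree zero is spanned by a unit $u$ with $u^2\in Ru$, so it contains $1$. This completes the induction.

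Now apply Lemmas \ref{sub} and \ref{twisted} to the $\wt D$-bimodule $\wt C$. They show that each $Dw$ has exactly one lift $\wt C_w$. Let $\wt w\in\wt C_w$ be a lift of $w$ of degree zero. By Nakayama's lemma $\wt C_w=\wt D\wt w=\wt w\wt D$. It follows that $\wt D\wt w_1\wt w_2$ is a subbimodule that lifts $Dw_1w_2$, so it is equal to $\wt C_{w_1w_2}$. In degree zero this is the last assertion.
\end{proof}

\subsection{Lifting Permutation Modules}

Let $\mu=(\mu_1,\dots,\mu_l)$ be a sequence of positive integers with sum $d$ and with $\mu_1=1$. Let $X$ be the $\Sigma$-set of all maps $\alpha:\{1,\dots,d\}\to\{1,\dots,l\}$ whose $i$-th fiber has $\mu_i$ elements. Let $L$ be the permutation module with basis $x_1,\dots,x_d$. We have $\Sigma$-linear maps
$$u_i:kX\to kX\otimes L,\qquad u_i(\alpha)=\sum_{\alpha(j)=i}\alpha\otimes x_j.$$
The following lemma is needed mainly for $p=2$, when $kX$ may have self-extensions.

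\begin{lemma}\label{perm}
Let $R$ be Artinian, and let $F$ and $\wt L$ be lifts of $kX$ and $L$ to $R\Sigma$. Suppose that $\sum_{\alpha\in X}\alpha$ lifts to an invariant vector of $F$, and that each $u_i$ lifts to a $\Sigma$-linear map $F\to F\otimes_R\wt L$. Then $F\cong RX$.
\end{lemma}
\begin{proof}
If all $\mu_i$ are equal to $1$, then $kX$ is free and the claim is clear. Otherwise we show, by induction on the length of $R$, that both $F$ and $\wt L$ have bases which lift the given ones and are permuted by $\Sigma$.

Take such bases modulo $\tau$ and lift them. Then $w$ acts on $F$ as $(1+\tau\beta(w))w_0$, where $w_0$ is the permutation matrix of $w$ and $\beta\in Z^1(\Sigma,\End_k(kX))$. Define $\beta^L$ in the same way. We must show that $\beta$ and $\beta^L$ are coboundaries. By Shapiro's lemma, the class of $\beta$ is determined by the homomorphisms $w\mapsto\beta(w)_{\alpha'\alpha}$ on the stabilizers of the pairs $(\alpha',\alpha)$. These stabilizers are generated by transpositions, and the same is true for $\beta^L$. So we fix a transposition $s$, write $\beta$ and $\beta^L$ for their values at $s$, and show that their entries between basis vectors fixed by $s$ are zero.

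Consider a $\Sigma$-linear map between two modules of this kind, with reduction $u$, and let $\beta_1$ and $\beta_2$ be the values at $s$ of the cocycles of its source and target. We can write the map as $U+\tau v$, where $U$ commutes with the permutation matrices. Then $\beta_2u-u\beta_1=v-s_0vs_0^{-1}$. Therefore the entries of $\beta_2u-u\beta_1$ between basis vectors fixed by $s$ vanish.

Apply this to $u_i$. For $\alpha$, $\alpha'$ and $j$ fixed by $s$ we get
\begin{equation}\label{entries}
\beta_{\alpha'\alpha}\,(\delta_{\alpha(j),i}-\delta_{\alpha'(j),i})+\delta_{\alpha,\alpha'}\sum_{\alpha(j')=i}\beta^L_{jj'}=0.
\end{equation}
If $\alpha\neq\alpha'$, then they differ at some $j$ fixed by $s$, because their fibers have the same sizes. Hence $\beta_{\alpha'\alpha}=0$. Next, let $j'$ be fixed by $s$. Since some $\mu_i$ is at least $2$, there is an $\alpha$ fixed by $s$ with $\alpha^{-1}(1)=\{j'\}$. Taking $\alpha'=\alpha$ and $i=1$ in (\ref{entries}) we get $\beta^L_{jj'}=0$.

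Finally, regard the invariant vector as a $\Sigma$-linear map $R\to F$. It gives $\sum_{\alpha\in X}\beta_{\alpha'\alpha}=0$ for every $\alpha'$ fixed by $s$. The relation $s^2=1$ gives $\beta_{\alpha',\alpha}+\beta_{\alpha',s\alpha}=0$, so the terms with $s\alpha\neq\alpha$ cancel in pairs. What remains is $\beta_{\alpha'\alpha'}=0$.
\end{proof}

\section{A Family of Modules That Determines the Characteristic}

\subsection{The Family $\cM$}\label{family}

Fix $q$ and an integer $a\geq2$. Put
$$Q=q^2,\qquad d=1+q+\dots+q^{a-1},\qquad\nu=Q(1+q+\dots+q^{d-1}),\qquad b_0=2Q(d+1),$$
$$\mu=(1,\ q/p,\ q-q/p,\ q^2,\dots,q^{a-1}).$$
Thus $\mu$ has $a+1$ positive parts, and their sum is $d$. Notice that $a$, $d$ and $\nu$ are congruent modulo $q-1$. Let $\cM$ consist of the functor $S^\mu$ and the functors
$$T^c\quad(a\leq c\leq\nu),\qquad S^c\quad(a<c\leq\nu),\qquad\text{where }c\equiv a\ \bmod\ q-1.$$

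Choose $n_0=n_0(q,a)$ so that the isomorphism in (F4) holds for all $n\geq n_0$, all pairs of functors in $\cM$, and all $b\leq b_0+1$. From now on $G=\Gamma/Z$ is a linear group of degree $n\geq n_0$ such that $z^a=1$ for all $z\in Z$, and $A=kG$. We regard the members of $\cM$ as $A$-modules by evaluating them at $V$.

Suppose that the members of $\cM$ have been lifted to some lift $\Lambda$ of $A$. By (F3) and Lemma \ref{flat}, the groups $\Ext^b_\Lambda$ between them, for even $b\leq b_0$, are free over $R$ and reduce to the groups described in Section \ref{functors}. We will use this without further comment.

\subsection{A Lift Forces $p=0$}

\begin{proposition}\label{propchar}
Let $\Lambda$ be a lift of $A$ to an Artinian ring $R$. If every module in $\cM$ lifts to $\Lambda$, then $p=0$ in $R$.
\end{proposition}
\begin{proof}
We denote the lifts by a tilde, write $T=T^d$ and $\Sigma=\Sigma_d$, and use the notation of Section \ref{wreath}. Let $E$ be the algebra $\Ext^*_\Lambda(\wt T,\wt T)$ modulo the elements of degree greater than $b_0$. It is a lift of the corresponding truncation of $\cE^{\otimes d}\rtimes\Sigma$.

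The algebra $C$ is a subalgebra of $E/\m E$, and the two agree in degrees less than $2Q$. Put $y_j=e_{h,j}$, where $Q=p^h$. Then $Y$ is a subbimodule of $(E/\m E)/C$, and the two agree in degrees less than $4Q$. The truncation does not affect $C$ or $Y$, since the top degree of $Y$ is $2Q+2d(Q-1)\leq b_0$.

\medskip
\emph{Step 1: $C$ and $Y$ lift.} Put $P^b=\Ext^b_\Lambda(\wt T,\wt S^\nu)$. The digits of $\nu$ in base $q$ have sum $d$. So, up to order, the only way to write $\nu$ as a sum of $d$ powers of $q$ is $\nu=Q+Qq+\dots+Qq^{d-1}$. By (F2) we have $P^b=0$ for $0<b<2Q$, and $P^0/\m P^0$ has a basis of maps $\theta_r$ indexed by the $d!$ orderings of this sum.

Moreover, $\theta_ry_j=0$ unless $j$ is the unique index with $q^{r_j}=Q$. For that index, $\theta_ry_j$ generates a free $k\Sigma$-module. It follows that the Yoneda product
$$\Phi:E^{2Q}\to\Hom_R(P^0,P^{2Q})$$
reduces to a map which is injective on $\bigoplus_jy_j\,k\Sigma$.

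Write $E^{2Q}=U_1\oplus U_2$, where $U_2$ lifts $\bigoplus_jy_j\,k\Sigma$ and $U_1$ lifts $C^{2Q}$. We can choose $U_1$ to be spanned by products of two elements of positive degree. All such products are killed by $\Phi$, because $P^b=0$ for $0<b<2Q$. On the other hand $\Phi$ is injective on $U_2$. Hence $U_1=\ker\Phi$, and $U_1$ contains \emph{all} such products.

Let $\wt C$ be the $R$-subalgebra of $E$ generated by the elements of degree less than $2Q$. It is generated by lifts of the $e_{i,j}$ with $i<h$ and of the $w\in\Sigma$. We have shown that, in degrees $\leq2Q$, it is a direct summand of $E$ that lifts $C$. The defining relations of $C$ have degree $\leq 2Q$, so they hold in $\wt C/\m\wt C$. Thus $C$ maps onto $\wt C/\m\wt C$, and the composite $C\to\wt C/\m\wt C\to E/\m E$ is the inclusion. It follows that $\wt C$ is a direct summand of $E$ that lifts $C$.

Choose lifts $\wt y_j\in E^{2Q}$ and put $\wt Y=\sum_j\wt y_j\wt C\subset E/\wt C$. This is a direct summand that lifts $Y$, and it is equal to $E/\wt C$ in degrees less than $4Q$. So it contains $c\,\wt y_j$ for every $c\in\wt C$ of degree less than $2Q$. These elements $c$ generate $\wt C$, hence $\wt Y$ is a $\wt C$-bimodule.

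\medskip
\emph{Step 2: $\Sigma$ acts on $\wt T$.} Let $\wt D$ and $\wt w$ be given by Proposition \ref{propwreath}. The module $\Hom_\Lambda(\wt T,\wt S^d)$ is free of rank one over $R$, on a lift $\wt\pi$ of $\pi$. So $E^0$ acts on it through a morphism of algebras $\chi:E^0\to R$. Rescale each $\wt w$ so that $\chi(\wt w)=1$. Then $\wt w_1\wt w_2=\wt{w_1w_2}$. Thus $\Sigma$ acts on $\wt T$, it normalizes $\wt D$, and it fixes $\wt\pi$.

\medskip
\emph{Step 3: $F=\Hom_\Lambda(\wt T,\wt S^\mu)$ is a permutation module.} Let $\Sigma$ act on $F$ by $f\mapsto f\wt w^{-1}$, and on $\wt L=\wt D^2$ by conjugation. By (F2) these modules lift $kX$ and $L$, where $\alpha\in X$ corresponds to $\theta_{\alpha,0}$. The product
$$F\otimes_R\wt L\to\Ext^2_\Lambda(\wt T,\wt S^\mu)$$
is $\Sigma$-linear. It is an isomorphism, because by (F2) it is one modulo $\m$.

Let $\sigma_i\in\Ext^2_A(S^\mu,S^\mu)$ be the class which is $e_0*\mathrm{id}$ on the $i$-th factor of $S^\mu$ and the identity on the others. We have $\sigma_i\theta_{\alpha,0}=\theta_{\alpha,0}\sum_{\alpha(j)=i}x_j$. So composition with a lift of $\sigma_i$ is a $\Sigma$-linear lift of $u_i$.

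Let $\wt\Delta:\wt S^d\to\wt S^\mu$ be a lift of the coproduct. Then $\wt\Delta\wt\pi$ is an invariant vector of $F$ that lifts $\sum\alpha$. Lemma \ref{perm} now gives $F\cong RX$.

\medskip
\emph{Step 4: the Frobenius map.} Let $\wt m:\wt S^\mu\to\wt S^d$ be a lift of the product. The invariant vector $\wt\Delta\wt\pi\in RX$ is nonzero modulo $\m$, so it is a unit times $\sum\alpha$. In the same way, composition with $\wt m$ is a unit times the augmentation $RX\to R\wt\pi$. Since $\End_\Lambda(\wt S^d)=R$, we get
$$\wt m\wt\Delta=u\,|X|\qquad\text{for some }u\in R^\times.$$

Now take a lift $\wt\psi:\wt T^a\to\wt S^d$ of the nonzero map
$$v_1\otimes v_2\otimes\dots\otimes v_a\mapsto v_1v_2^{q}\cdots v_a^{q^{a-1}}.$$
Since $\mu$ has more than $a$ positive parts, (F2) shows that $\Hom_\Lambda(\wt T^a,\wt S^\mu)=0$. Hence $u|X|\wt\psi=\wt m\wt\Delta\wt\psi=0$. But $\wt\psi$ belongs to a basis of a free $R$-module, so $|X|=0$ in $R$. Finally,
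$$|X|=\binom{d}{1,q,\dots,q^{a-1}}\binom{q}{q/p}.$$
By Kummer's theorem the first factor is prime to $p$, and the second is divisible by $p$ exactly once. Therefore $p=0$ in $R$.
\end{proof}

\section{Deformations of the Group Algebra}

\subsection{The Space of Obstructions}

Let $\mathcal O$ be the vector space of all families $(\xi_M)_{M\in\cM}$, with $\xi_M\in\Ext^2_A(M,M)$, such that
$$\xi_Nf=f\xi_M\qquad\text{for all }M,N\in\cM\text{ and }f\in\Ext_A^b(M,N),\ b\leq2p.$$
Suppose that $\m J=0$ and that all the modules in $\cM$ have been lifted modulo $J$. Then every such $f$ lifts modulo $J$ as well. So, by Lemma \ref{obs}, the obstructions of these modules form an element of $J\otimes_k\mathcal O$. To bound $\mathcal O$ we first show that classes of degree two are detected on tensor powers.

\begin{lemma}\label{detect}
Let $\xi\in\Ext^2_\cF(S^\lambda,S^\lambda)$, where $\lambda$ has sum $c\geq q+1$. If $\xi\theta=0$ for all maps $\theta$ from $T^c$ or $T^{c-q+1}$ to $S^\lambda$, then $\xi=0$. When $\lambda=(c)$, the maps from $T^{c-q+1}$ are enough.
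\end{lemma}
\begin{proof}
We begin with a remark about the case $q=2$. The sequence $0\to\bigwedge^2\to T^2\to S^2\to0$ gives $\Ext^2_\cF(\bigwedge^2,I)\cong\Ext^3_\cF(S^2,I)=0$. The sequence $0\to I\to S^2\to\bigwedge^2\to0$ then shows that the restriction of $\kappa$ along $v\mapsto v^2$ is nonzero. We normalize $\kappa$ so that this restriction is $e_0$.

By (F3) we can write
$$\xi=\sum_{i,i'}e_0^{ii'}*f_{ii'}+\sum_{i,i'}\kappa^{ii'}*g_{ii'}.$$
Here $e_0^{ii'}$ and $\kappa^{ii'}$ are the copies of $e_0$ and $\kappa$ that go from the factor $i$ to the factor $i'$, the classes $f_{ii'}$ and $g_{ii'}$ have degree zero, and the second sum is present only if $q=2$.

Let $\theta=\theta_{\alpha,r}$. The elements $v^{q^r}$ are primitive, so $\Delta\theta$ is a sum over the ways of distributing the vectors $v_j$ between the two tensor factors. In $\xi\theta$, the class $e_0^{ii'}$ receives a single vector $v_j$ with $r_j=0$. The class $\kappa^{ii'}$ receives either a single vector $v_j$ with $r_j=1$, or two vectors. The terms of the last kind vanish, since $\Ext^2_\cF(T^2,I)=0$.

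Let $\theta'$ be obtained from $\theta$ by omitting $v_j$. If $\xi\theta=0$, then the terms that involve $x_j$ in the basis (F2) give, for every $i'$,
$$f_{\alpha(j),i'}\,\theta'=0\quad\text{if }r_j=0,\qquad\qquad g_{\alpha(j),i'}\,\theta'=0\quad\text{if }q^{r_j}=2.$$
When all the exponents other than $r_j$ are zero, $\theta'$ is onto. So the maps from $T^c$ give $f_{ii'}=0$ and, if $q=2$, the maps from $T^{c-1}$ give $g_{ii'}=0$.

If $\lambda=(c)$, then $f_{11}\in\End_\cF(S^{c-1})$ is a scalar. We obtain $f_{11}=0$ from the map $T^{c-q+1}\to S^c$ with $r=(1,0,\dots,0)$, by taking $j=2$.
\end{proof}

\begin{proposition}\label{propline}
The space $\mathcal O$ has dimension at most one.
\end{proposition}
\begin{proof}
Let $(\xi_M)\in\mathcal O$, and write $\xi_{T^c}=\sum_w\xi_ww$, where $\xi_w$ is a linear form in $x_1,\dots,x_c$. Since $\xi_{T^c}$ commutes with $e_{1,j}$, we have $\xi_w(e_{1,w(j)}-e_{1,j})=0$ for all $j$. So $\xi_w=0$ for $w\neq1$. Since $\xi_{T^c}$ also commutes with $\Sigma_c$, we get
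$$\xi_{T^c}=s_c(x_1+\dots+x_c)\qquad\text{with }s_c\in k.$$

It is enough to show that the whole family vanishes if $s_a=0$. Suppose that $s_c=0$ with $c<\nu$, and put $c'=c+q-1$. Then $\xi_{S^{c'}}\theta=0$ for all $\theta:T^c\to S^{c'}$, so $\xi_{S^{c'}}=0$ by Lemma \ref{detect}. It follows that $s_{c'}\,\pi\,(x_1+\dots+x_{c'})=0$, and (F2) gives $s_{c'}=0$. By induction, the family vanishes on all the modules $T^c$ and $S^c$ in $\cM$. One more application of Lemma \ref{detect} gives $\xi_{S^\mu}=0$.
\end{proof}

\subsection{The Main Theorem}

Put $K=k((t))$. A subscript $K$ denotes extension of scalars from $k[[t]]$ to $K$.

\begin{theorem}\label{main}
Let $q$ be a power of $p$, $a\geq2$ and $n\geq n_0(q,a)$. Let $G=\Gamma/Z$ be a linear group of degree $n$ over $\Fq$ such that $Z$ acts trivially on $V^{\otimes a}$, and let $\Lambda$ be any deformation of $kG$. Then the $kG$-module $V^{\otimes a}$ has a lift $\wt T$ to $\Lambda$, unique up to isomorphism, and
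$$\dim_K\Ext^2_{\Lambda_K}(\wt T_K,\wt T_K)=a\cdot a!.$$
In particular, $\Lambda_K$ is not semisimple.
\end{theorem}
\begin{proof}
Let $W_2$ be the ring of Witt vectors of length two over $k$. The group ring $W_2G$ is a lift of $A=kG$. The obstructions to lifting the modules in $\cM$ to $W_2G$ form an element $p\otimes\omega$, with $\omega\in\mathcal O$. Since $p\neq0$ in $W_2$, Proposition \ref{propchar} and Lemma \ref{obs} show that $\omega\neq0$. By Proposition \ref{propline} we have $\mathcal O=k\omega$.

Suppose that all the modules in $\cM$ have been lifted to $\Lambda/t^s\Lambda$, for some $s\geq1$. The obstructions to extending these lifts to $\Lambda/t^{s+1}\Lambda$ form an element $t^s\otimes c\omega$, with $c\in k$. We claim that $c=0$. Consider the fiber products
$$R'=k[t]/(t^{s+1})\times_kW_2,\qquad\Lambda'=\Lambda/t^{s+1}\Lambda\times_AW_2G.$$
The ring $R'$ is Artinian and local, and $\Lambda'$ is a lift of $A$ to $R'$, with a basis indexed by $G$. We write $t^s$ for the element $(t^s,0)$ of $R'$, and note that $p=(0,p)$. The ideal $J=kt^s\oplus kp$ is killed by the maximal ideal, and $\Lambda'/J\Lambda'=\Lambda/t^s\Lambda$.

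The lifted differentials that define the two obstructions have the same reduction over $A$. So together they give a lifted differential over $\Lambda'$. The resulting obstruction is
$$t^s\otimes c\omega+p\otimes\omega=(ct^s+p)\otimes\omega\in J\otimes_k\mathcal O.$$
It vanishes over the ring $R=R'/(ct^s+p)$. Hence all the modules in $\cM$ lift to $\Lambda'\otimes_{R'}R$, and Proposition \ref{propchar} gives $p=0$ in $R$. This means that $p$ lies on the line spanned by $ct^s+p$ in $J$, so $c=0$.

Thus the lifts extend from each order to the next. Passing to the limit, we get a lift $\wt T$ of $T^a=V^{\otimes a}$ to $\Lambda$. It is unique because $\Ext^1_A(T^a,T^a)=0$. By Lemma \ref{flat} and (F2), the $k[[t]]$-module $\Ext^2_\Lambda(\wt T,\wt T)$ is free of rank $a\cdot a!$. Inverting $t$ completes the proof.
\end{proof}

\begin{corollary}\label{cor}
For every power $q$ of $p$ there is an integer $n_0$ with the following property. If $G$ is a linear group of degree $n\geq n_0$ over $\Fq$, and $k_0$ is any field of characteristic $p$, then no deformation of $k_0G$ is separable over $k_0((t))$. In particular, the Donald--Flanigan conjecture fails for $GL_n(\Fq)$, $SL_n(\Fq)$, $PGL_n(\Fq)$ and $PSL_n(\Fq)$.
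\end{corollary}
\begin{proof}
Separability is preserved by extension of scalars, so we can replace $k_0$ by its algebraic closure. Now apply Theorem \ref{main} with $a=2(q-1)$. For this value of $a$, all scalar matrices act trivially on $V^{\otimes a}$.
\end{proof}

\begin{remark}
The integer $n_0$ comes only from the stability range in (F4). It depends on $q$, and it is very large. Our argument says nothing about linear groups of small degree, or about the other groups of Lie type.
\end{remark}

\section{A $B$-algebra Structure on Every Deformation}

In this section $q$ is odd, $SL_n(\Fq)\subset G\subset GL_n(\Fq)$ with $n\geq n_0(q,2)$, and $A=kG$. The $A$-module $M=S^2(V)$ is simple, and it is a direct summand of $T^2$. So $\Ext^1_A(M,M)=\Ext^3_A(M,M)=0$, and $\Ext^2_A(M,M)\neq0$ by (F3). Put
$$z_0=\sum_{g\in G}\mathrm{tr}(g^{-1},M)\,g,\qquad B=k[x]/(x^2).$$

\begin{proposition}\label{propB}
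For every deformation $\Lambda$ of $A$, the element $z_0$ lifts to a central element $z\in\Lambda$ with $z^2=0$. In other words, $x\mapsto z_0$ defines a $B$-algebra structure $\varepsilon:B\to A$ which extends to every deformation of $A$.
\end{proposition}
\begin{proof}
By Theorem \ref{main} the module $T^2$ lifts to $\Lambda$. Its endomorphisms lift by Lemma \ref{flat}, and idempotents lift over $k[[t]]$. So $M$ has a lift $\wt M$. The map $\rho:\Lambda\to\End_{k[[t]]}(\wt M)$ is onto by Nakayama's lemma. Consider the two-sided ideal
$$\mathfrak a=\{u\in\Lambda:(\ker\rho)u=0\}=\Hom_\Lambda(\Lambda/\ker\rho,\Lambda).$$
Since $A$ is self-injective, Lemma \ref{flat} shows that $\mathfrak a$ lifts the analogous ideal of $A$. That ideal consists of the elements $\sum_g f(g^{-1})g$, where $f$ is a matrix coefficient of $M$. As a bimodule it is isomorphic to $\End_k(M)$, with $z_0$ corresponding to the identity. By the K\"unneth formula this bimodule has no self-extensions. Hence $\mathfrak a\cong\End_{k[[t]]}(\wt M)$ as $\Lambda$-bimodules, by an isomorphism that lifts the previous one.

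Let $z\in\mathfrak a$ correspond to the identity. Then $z$ is central and it lifts $z_0$. Its image $c=\rho(z)$ is a scalar, and $z^2=cz$. If $c\neq0$, then $z/c$ is a central idempotent that splits off $\End_K(\wt M_K)$ as a direct factor of $\Lambda_K$, so $\wt M_K$ is projective. This is impossible, because $\Ext^2_\Lambda(\wt M,\wt M)$ is a nonzero free $k[[t]]$-module. Therefore $z^2=0$.
\end{proof}

\begin{remark}
In the language of \cite{st}, Proposition \ref{propB} says that every deformed product on $A[[t]]$ is the member $m_{1,t}$ of an associative family of products $\{m_{\alpha,t}\}_{\alpha\in B}$. So a class in $H^2(A,A)$ can be the first order term of a deformation only if it comes from the secondary Hochschild cohomology group $H^2((A,B,\varepsilon);A)$.
\end{remark}

\end{document}
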